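\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{parskip}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}

\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\Q}{\mathbf Q}
\newcommand{\bx}{\mathbf x}
\newcommand{\bH}{\mathbf H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hur}{\operatorname{Hur}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Id}{\operatorname{Id}}

\begin{document}

\title[The autonomous metric in higher dimensions]{The autonomous metric and quasi-morphisms on groups of Hamiltonian diffeomorphisms in higher dimensions}
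\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be a closed oriented surface of genus $g>1$ and let $N$ be a closed simply connected monotone symplectic manifold with semisimple quantum cohomology, for example $\mathbf{CP}^n$. We construct an infinite dimensional space of homogeneous quasi-morphisms on $\Ham(\Sigma\times N)$ which are Lipschitz in the Hofer metric and vanish on every autonomous diffeomorphism.

It follows that in every even dimension there are closed symplectic manifolds whose autonomous metric is unbounded. This answers a question of Brandenbursky for these manifolds. Moreover, for each $m$ there are Hamiltonian diffeomorphisms of $\Sigma\times N$ arbitrarily far, in the Hofer metric, from all products of $m$ autonomous ones.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega)$ be a closed symplectic manifold. A Hamiltonian diffeomorphism is \emph{autonomous} if it is the time-one map of a time-independent Hamiltonian. Such maps generate the group $\Ham(M)$, and one would like to know whether a bounded number of them always suffices.

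For surfaces it does not. This was shown by Gambaudo and Ghys for the sphere \cite{GG}, by Brandenbursky and K\k{e}dra for the disc \cite{BK1}, by Brandenbursky for genus greater than one \cite{B}, and by Brandenbursky, K\k{e}dra and Shelukhin for the torus \cite{BKS}. In \cite{B} Brandenbursky asked what happens when $\dim M>2$. As far as we know, the answer has not been known for any closed manifold of such dimension. For $\R^{2n}$, three autonomous maps suffice \cite{BK2}.

The proofs for surfaces average a quasi-morphism over trajectories, and they use the fact that the orbits of an autonomous flow are disjoint simple curves. In higher dimensions every free homotopy class contains an orbit of an autonomous flow, so this argument is not available. We show that on $\Sigma\times N$ the orbits which \emph{matter in Floer homology} are nevertheless simple, and we replace the average by a spectral invariant.

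\subsection{The construction and main results}

Throughout the paper $\Sigma$ is a closed surface of genus $g>1$ with an area form of arbitrary total area $a$, and
$$k:=2g-2.$$
The manifold $N$ is closed, simply connected and monotone, and its quantum cohomology over the universal Novikov field is a product of fields. Examples are a point, $\mathbf{CP}^n$, complex Grassmannians, and monotone products of these. We put
$$M:=\Sigma\times N,\qquad \omega:=\omega_\Sigma\oplus\omega_N .$$

A real function $\varphi$ on a group is a \emph{quasi-morphism} if its \emph{defect} $\sup|\varphi(fh)-\varphi(f)-\varphi(h)|$ is finite. It is \emph{homogeneous} if it restricts to a homomorphism on each cyclic subgroup, see \cite{Cal}. Call a conjugacy class in $\pi_1(M)=\pi_1(\Sigma)$ \emph{simple} if it is trivial or is a power of a simple closed curve. Let $\cQ$ be the set of homogeneous quasi-morphisms on $\pi_1(\Sigma)$ which have defect at most $1$ and vanish on simple classes.

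To a Hamiltonian on $M$ we associate a chain complex generated by collections $\bx$ of periodic orbits of total period $k$. Its differential counts solutions of the Floer equation on $k$-sheeted branched covers of the cylinder, and each branch point costs a fixed large amount of action. This cost allows us to add to the action of $\bx$ the number
$$\Phi(\bx):=\sum_{x\in\bx}\varphi(x),\qquad\varphi\in\cQ,$$
and still have a filtered complex. The canonical linear system of $\Sigma$ singles out a homology class, whose homogenized spectral invariant we denote by $\mu_\varphi$. We set $\Psi_\varphi:=\mu_\varphi-\mu_0$.

\begin{thm}\label{T:qm}
For every $\varphi\in\cQ$ the function $\Psi_\varphi$ is a homogeneous quasi-morphism on $\Ham(M)$. It is $k$-Lipschitz in the Hofer metric and vanishes on all autonomous diffeomorphisms of $M$.
\end{thm}

View $\Sigma$ as a cyclic chain of twice-holed tori $\Sigma^{1},\ldots,\Sigma^{g-1}$.

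\begin{thm}\label{T:indep}
For any $i_1,\ldots,i_m\in\{1,\ldots,g-1\}$, not necessarily distinct, there are $f_j\in\Ham(\Sigma)$ supported in the interior of $\Sigma^{i_j}$, and linear combinations $\Psi_1,\ldots,\Psi_m$ of the $\Psi_\varphi$, such that $\Psi_i(f_j\times\Id)=\delta_{ij}$. In particular, the $\Psi_\varphi$ span an infinite dimensional space.
\end{thm}

\subsection{Applications}

\subsubsection{Autonomous metric}
Let $\|f\|_{\Aut}$ be the least number of autonomous diffeomorphisms whose product is $f$. The \emph{autonomous metric} $\|fh^{-1}\|_{\Aut}$ is bi-invariant.

\begin{thm}\label{T:main}
The autonomous metric on $\Ham(\Sigma\times N)$ is unbounded. With respect to this metric:
\begin{enumerate}
\item there is a bi-Lipschitz monomorphism $\Z^{g-1}\to\Ham(\Sigma\times N)$;
\item for every $m$ there is a bi-Lipschitz embedding of the metric space $\Z^m$ into $\Ham(\Sigma\times N)$.
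\end{enumerate}
\end{thm}

\subsubsection{Hofer metric}
The Hofer norm of $f$ is the infimum of $\int_0^1(\max H_t-\min H_t)\,dt$ over all $H$ generating $f$. Let $\Aut^m$ be the set of products of $m$ autonomous diffeomorphisms.

\begin{thm}\label{T:Hofer}
There are $f\in\Ham(\Sigma\times N)$ and $c,C>0$ such that
$$d_{\rm Hofer}(f^r,\Aut^m)\geq cr-Cm\qquad\text{for all } r,m\geq1.$$
\end{thm}

\textbf{Remarks.}
\begin{enumerate}
\item
Polterovich and Shelukhin conjectured that the Hofer distance to $\Aut^1$ is always unbounded. This is known for surfaces and for various manifolds of higher dimension, including some products with surfaces; see \cite{PS1,PSSt,W,PS3} and the references there. Theorem \ref{T:Hofer} treats all $m$.

\item
That a field summand of quantum cohomology gives a quasi-morphism is a discovery of Entov and Polterovich \cite{EP}. Symmetric products with a weight on the diagonal come from \cite{MSm,PS2,CGHMSS}. Our complex is modelled on the bulk-deformed orbifold Floer complex of $\Sym^k M$ due to Mak, Seyfaddini and Smith \cite{MSS}. The closest precedent for the correction $\Phi$ is \cite{PS3}, where the weight on the diagonal bounds the change of a braid quasi-morphism along a Floer strip in $\Sym^4(S^2)$. For quasi-morphisms vanishing on simple curves see \cite{Cal2,B2}.

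\item
We do not settle the question of \cite{B} for all closed manifolds. Also, on a fixed manifold we obtain undistorted \emph{subgroups} only up to rank $g-1$.
\end{enumerate}

\section{Proofs}

We use without proof the standard transversality, compactness, gluing and orientation theorems for the perturbed Cauchy--Riemann equation in a spherically monotone manifold, and the resulting ordinary Floer theory \cite{FH,HS,McS,PSS,RT}.

\subsection{Conventions}\label{S:conv}

Our sign convention is $\iota_{X_H}\omega=-dH$. Let $\Lambda$ be the algebraically closed field of series $\sum c_iT^{\lambda_i}$ with $c_i\in\mathbf C$ and $\lambda_i\to+\infty$, and let $\Lambda_0$ be its valuation ring. All complexes are $\Z/2$-graded and finite dimensional over $\Lambda$. They come with a basis and a real function $\ell$ on it, the \emph{level}. We put $\ell(\sum \lambda_xx)=\max(\ell(x)-\val\lambda_x)$ and $\|\cdot\|=\exp\ell$. The level of a homology class is the least level of a representative.

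Fix a hyperbolic metric on $\Sigma$ and write $\omega_\Sigma=\omega_{\rm hyp}+d\theta$, where $\omega_{\rm hyp}$ is a constant multiple of the hyperbolic area form. Given a periodic orbit $x$, cap its projection to $N$ by a disc, and join its projection to $\Sigma$ by a cylinder to a closed geodesic or a point. Its \emph{action} is
$$\cA(x)=\int_xH\,dt-\int_{\rm cylinder}\omega_{\rm hyp}-\int_x\theta-\int_{\rm disc}\omega_N .$$
The second term does not depend on the cylinder, since tori in $\Sigma$ have degree zero. It is bounded by a constant times the length of $x$, as one sees from the bounded primitive of $\omega_{\rm hyp}$ in Fermi or polar coordinates. The total action of a null-homologous collection of orbits depends neither on $\theta$ nor on the metric. Indeed, a $2$-chain bounded by closed geodesics has hyperbolic area in $2\pi\Z$, and so this area is constant when the metric varies.

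For a compact oriented surface $F$ let $\chi^-(F)$ be the sum of $\max(0,-\chi)$ over its components. If $u\colon F\to\Sigma$ has geodesic or constant boundary and $\varphi\in\cQ$, then
\begin{equation}\label{E:chi}
\Big|\int_Fu^*\omega_{\rm hyp}\Big|\leq \frac{\operatorname{area}\Sigma}{k}\,\chi^-(F),\qquad
\Big|\sum_{c\subset\partial F}\varphi(u(c))\Big|\leq\chi^-(F).
\end{equation}
The first inequality follows by straightening, and the second from the relation in $\pi_1(F)$, see \cite{Cal}.

\subsection{Orbits of autonomous flows}

For a non-trivial conjugacy class $\gamma$ let $C_\gamma(H)$ be the ordinary Floer complex in this class, filtered by action. It is acyclic, so the homology $\bH_\gamma(H)$ of the $\Lambda_0$-complex $C^{\leq0}_\gamma(H)$ is a finite sum of modules $\Lambda_0/T^{\beta_i}$. The largest $\beta_i$ is the \emph{boundary depth} $\beta_\gamma(H)$. It is Lipschitz in $H$, and hence it is defined for degenerate $H$ as well. The complex $C_\gamma(H)$ has a contraction which raises the level by at most $\beta_\gamma(H)$. See \cite{U,UZ}.

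\begin{prop}\label{P:simple}
There is a constant $\beta_N$, depending only on $N$, such that $\beta_\gamma(H)\leq\beta_N$ for every autonomous $H\colon M\to\R$ and every non-simple class $\gamma$.
\end{prop}

\begin{proof}
Here $O(1)$ denotes numbers bounded in terms of $N$. Degenerate Hamiltonians are replaced by small perturbations. This introduces factors $T^\varepsilon$ with arbitrarily small $\varepsilon$, which we omit.

Let $e_N$ be a primitive idempotent of $QH(N)$. Choose $c>0$ so that $\fp=T^ce_N$ has coefficients in $\Lambda_0$. Then $\fp^2=T^c\fp$, and $\fp$ acts on $\bH_\gamma(H)$. Let $b_\gamma(H)$ be the least $b\geq0$ with $T^b\fp\,\bH_\gamma(H)=0$. It is Lipschitz in $H$, and $b_\gamma(-H)=b_{\gamma^{-1}}(H)$ by duality. Since the primitive idempotents add up to $1$, it is enough to bound $b_\gamma(H)$. We write $\bH^R$ for the homology of $C^{\leq0}/T^R$.

\textbf{Step 1.} Let $h_+,h_-\geq0$ be autonomous Hamiltonians with disjoint supports. In every non-trivial class the continuation map
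\begin{equation}\label{E:MV1}
C^{\leq0}(h_++h_-)\to C^{\leq0}(h_+)\oplus C^{\leq0}(h_-)
\end{equation}
is an isomorphism, and the sequence $\bH(h_+)\to\bH(h_+-h_-)\to\bH(-h_-)$ is exact. These are cases of the Mayer--Vietoris property of Varolgunes \cite{V}, whose argument we recall.

Perturb $h_\pm$ only inside $\{h_\pm>0\}$, where its non-contractible orbits lie, and use linear homotopies. The solutions which preserve the action are the constant cylinders over common orbits. Hence \eqref{E:MV1} is an isomorphism modulo the maximal ideal of $\Lambda_0$, and so it is an isomorphism. The composite $C(h_+)\to C(-h_-)$ is homotopic to a map which factors through the zero complex of the Hamiltonian $0$. The homotopy strictly lowers the action, since $h_+$ and $-h_-$ have no common orbit. The total complex built from the two maps and the homotopy is therefore acyclic modulo the maximal ideal, and so it is acyclic. This gives exactness. Consequently
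\begin{equation}\label{E:MV2}
b_\gamma(h_+-h_-)\leq b_\gamma(h_+)+b_{\gamma^{-1}}(h_-)+c .
\end{equation}

\textbf{Step 2.} Suppose that $h$ is autonomous, $\gamma\neq0$ in $H_1(\Sigma)$ and $b_\gamma(h)>R>3c$. We claim that there are $x\in\bH^R_\gamma(h)$ and $y\in\bH^R_{\gamma^{-1}}(-h)$ whose product $xy\in QH(M;\Lambda_0/T^R)$ satisfies
\begin{equation}\label{E:PD}
\fp*xy\equiv\lambda\,{\rm PD}(\gamma)\otimes\fp\pmod{T^{R-O(1)}},\qquad \val\lambda=O(1).
\end{equation}

There is $z\in\bH^R_\gamma(h)$ with $T^{R-2c}\fp z\neq0$. Otherwise $T^{R-2c}\fp\bH\subset T^R\bH$, because $\bH/T^R\bH$ embeds in $\bH^R$. Applying $\fp$ and Nakayama's lemma would give $T^{R-c}\fp\bH=0$.

Let $\Delta$ be the operator counting continuation cylinders from the perturbed $h$ to its rotation by a variable time $\vartheta\in\R/\Z$. Since $h$ is autonomous, $\Delta$ does not raise the action. For $\xi\in H^1(\Sigma;\Q)$ we have
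$$\xi\Delta+\Delta\xi=\pm\xi(\gamma)\quad\text{on }\bH^R_\gamma(h).$$
To see this, impose the constraint $\xi$ at a point moving along a path which joins $t=0$ at the input to $t=\vartheta$ at the output. The ends of the path give the left side. The paths for $\vartheta=0$ and $\vartheta=1$ differ by a turn around the cylinder, which gives the right side.

Take $\xi(\gamma)=1$, multiply the identity by $\fp$ on both sides, and apply it to $z$. We get $T^{R-3c}\xi\fp x\neq0$ for $x=z$ or for $x=\Delta\fp z$. By Poincar\'e duality there is $y$ with $\val\int_M\xi*\fp*xy<3c$. We may assume that $x$ and $y$ are homogeneous, so that $xy$ is odd. As $QH(N)$ is even and $e_N$ spans an ideal, $\fp*xy=\sigma\otimes\fp$ with $\sigma\in H^1(\Sigma;\Lambda_0)$.

A class $\xi'$ with $\xi'(\gamma)=0$ vanishes on the cyclic centralizer of $\gamma$. Its pull-back to the component $\gamma$ of the loop space is then exact, so it acts by zero on $\bH^R_\gamma(h)$. Thus $\int_\Sigma\xi'\cup\sigma\equiv0$ modulo $T^{R-O(1)}$, because $\int_N\fp\neq0$. This proves \eqref{E:PD}.

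\textbf{Step 3.} Let $h_\pm$ be as in Step 1, and let $\gamma_+,\gamma_-$ have non-zero algebraic intersection number. Then
\begin{equation}\label{E:min}
\min\big(b_{\gamma_+}(h_+),\,b_{\gamma_-}(h_-)\big)=O(1).
\end{equation}
Indeed, suppose that both numbers exceed $R$, and take $x_\pm,y_\pm$ from Step 2. The product $x_+x_-\in\bH^R(h_++h_-)$ lies in classes homologous to $\gamma_++\gamma_-\neq0$. Its image in $\bH^R(h_\pm)$ is the product of $x_\pm$ with the image of $x_\mp$ in $\bH^R_{\gamma_\mp}(0)=0$. So $x_+x_-=0$ by \eqref{E:MV1}. All Hamiltonians involved commute, and hence
$$(x_+y_+)*(x_-y_-)=\pm(x_+x_-)(y_+y_-)=0.$$
By \eqref{E:PD}, the integral of $\fp^2$ times the left side equals $\pm\lambda_+\lambda_-(\gamma_+\cdot\gamma_-)\int_N\fp^2$ modulo $T^{R-O(1)}$. Thus $R=O(1)$.

\textbf{Step 4.} Let $\gamma$ be non-simple, with primitive root $\delta$. Some conjugate $\delta'$ of $\delta$ has an axis which crosses the axis of $\delta$. Then $\langle\delta,\delta'\rangle$ is the group of a one-holed torus, whose compact core embeds in a finite cover $\Sigma'$ of $\Sigma$ by Scott's theorem \cite{Sc}. So $\gamma$ and $\gamma^{-1}$ have closed lifts $\gamma_+$ and $\gamma_-$ to $\Sigma'$ with $\gamma_+\cdot\gamma_-\neq0$. Their centralizers lift too. Hence lifting identifies the corresponding components of the loop spaces and the filtered Floer complexes.

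Let $\chi\geq0$ be a smooth function which is uniformly close to $\max(\cdot,0)$ and vanishes near $(-\infty,0]$. For $s\in\R$ put $h_\pm=\chi(\pm(H-s))$. We have $h_+=0$ for $s\gg0$ and $h_-=0$ for $s\ll0$. So $b_\gamma(h_+)=b_{\gamma^{-1}}(h_-)$ for some $s$. By \eqref{E:min}, applied on $\Sigma'\times N$, both numbers are $O(1)$. Since $h_+-h_-$ is close to $H-s$, inequality \eqref{E:MV2} finishes the proof.
\end{proof}

\subsection{Floer theory of branched covers}

Fix a number
$$\eta>2\max(a+2,\ \beta_N+1)$$
which is not a rational multiple of a period of $\omega_N$. With this $\eta$, the constructions below apply to every area form on $\Sigma$ of total area at most $2a$.

Call $H$ \emph{non-degenerate} if its orbits of periods $1,\ldots,k$ are non-degenerate. A \emph{generator} $\bx$ is a permutation $\sigma\in S_k$ together with trajectories $x_1,\ldots,x_k\colon[0,1]\to M$ such that $x_i(1)=x_{\sigma(i)}(0)$ and $\sum x_i$ is null-homologous. Each cycle of $\sigma$ gives a periodic orbit. Let $C(H)$ be spanned by the generators, with level
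$$\ell_\varphi(\bx)=\cA(\bx)+\Phi(\bx),\qquad\varphi\in\cQ,$$
where both terms are sums over these orbits. For each $\sigma$ choose regular tame almost complex structures $J^\sigma$ on its cycles. Let $d_0$ be the tensor product differential of the corresponding ordinary Floer complexes. No symmetry is imposed on $J^\sigma$.

Let
$$A=\bigoplus_{\mu}H^*(M^{l(\mu)};\Lambda)^{\Aut\mu},$$
where $\mu$ runs over partitions of $k$, $l(\mu)$ is the number of parts, and $\Aut\mu$ permutes equal parts. Equip $A$ with the sum $(\cdot,\cdot)$ of the Poincar\'e pairings divided by $|\Aut\mu|\prod\mu_i$.

A \emph{base} $S$ is a connected Riemann surface of genus zero with the following data:
\begin{itemize}
\item cylindrical input and output ends, labelled by non-degenerate Hamiltonians;
\item marked points, labelled by elements of $A$;
\item a $1$-form $\mathbf K$ with values in $C^\infty(M)$, equal to $H\,dt$ on an end labelled by $H$.
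\end{itemize}
Its \emph{curvature} is the integral over $S$ of the fibrewise maximum of the curvature of $\mathbf K$.

Let $\Hur_b(S)$ be the space of $k$-sheeted holomorphic covers $F\to S$, possibly disconnected, with $b$ ordered simple branch points, any ramification over the marked points, and a numbering of the sheets along the ray $t=0$ of each end. We compactify it by admissible covers \cite{ACV} when special points collide, and by breaking off cylinders when branch points escape to an end. The result is a compact oriented orbifold with corners. Collisions have codimension two and breaking has codimension one.

We count rigid pairs consisting of a cover and a map $u\colon F\to M$ such that
\begin{equation}\label{E:Floer}
(du-X_{\mathbf K})^{0,1}_J=\nu .
\end{equation}
The map is asymptotic to generators at the ends, and over the marked points it is constrained to cycles dual to the labels. The domain-dependent data $(J,\nu)$ are chosen below. A solution has weight
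$$\pm\frac{T^{\,\omega_N(u)+\eta b}}{b!\,(k!)^{\#\,\rm outputs}},$$
where $\omega_N(u)$ is the area of its capped projection to $N$. The area in $\Sigma$ is not recorded. Summing over $b\geq0$ gives an operator $Z_S$ from the tensor product of the input complexes to that of the output complexes. The cylinder with $\mathbf K=H\,dt$ and $b\geq1$, taken modulo translation, gives in the same way an operator $d'$ on $C(H)$.

\begin{prop}\label{P:TQFT}
The data can be chosen so that the following hold.
\begin{enumerate}
\item $d=d_0+d'$ is a differential, $d_0$ does not raise $\ell_\varphi$, and $d'$ lowers $\ell_\varphi$ by at least $\eta/2$.
\item $Z_S$ is a chain map. A deformation of the base or of the data gives a chain homotopy. Gluing two bases along an end corresponds, up to chain homotopy, to composition.
\item If all bases involved have curvature at most $\kappa$, then these maps and homotopies raise $\ell_\varphi$ by at most $k\kappa+C$. Here $C$ depends only on $a$, $k$, the number of ends and the labels of the marked points.
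\item Suppose that $\mathbf K$ vanishes near a circle in $S$ which separates it into $S'$ and $S''$. Collapse the circle to a new marked point on each side. Then, on homology, $Z_S=\sum_i Z_{S'}(a_i)\otimes Z_{S''}(a^i)$, where $a_i$, $a^i$ are dual bases of $A$ and the usual sign rule applies.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{The data.} On an end with monodromy $\sigma$ we require $J=J^\sigma$ and $\nu=0$. We also require $\nu=0$ near nodes. Covers may have automorphisms, and the sheets over a long neck are not numbered. For these two reasons we use multivalued data, as in \cite{CMS}. Locally on $\Hur_b(S)$ they consist of finitely many smooth choices of $(J,\nu)$, with positive rational weights of sum one, permuted by the isotropy group. Solutions are counted with these weights, in the orbifold sense.

We choose the data by induction on $b$, first for the cylinder modulo translation and then for bases and their deformations. Near a broken cover, number the sheets over each neck in all $k!$ ways, each with weight $1/k!$, and glue the data already chosen on the pieces. These prescriptions agree at corners, since different necks are numbered independently. Tame almost complex structures form a convex set under the Cayley transform, so the data extend to the interior by a partition of unity.

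A generic small multivalued change of $\nu$ in the interior makes all moduli spaces regular. This includes those over nodal covers, because $\nu$ may vary freely on every component of $F$. We keep $\nu$ so small that it contributes less than $b$ to the energy inequality on the cylinder modulo translation, and less than $b+1$ on a base. These bounds are compatible with breaking.

\textbf{Compactness and boundary.} Fix $b$, the asymptotics and the index. By \eqref{E:chi} the projection of $u$ to $\Sigma$ lies in finitely many relative classes. The index and monotonicity then bound $\omega_N(u)$. So the energy is bounded. Sphere bubbles and nodal covers occur in codimension at least two. Hence the zero-dimensional spaces are finite.

Apart from the ends of a deformation, a one-dimensional space has two kinds of boundary points. Either an ordinary Floer cylinder breaks off at an end, which gives a composition with $d_0$, or the cover breaks. In the second case the weight $1/k!$ of a numbering of the neck is the factor attached to the new output, and the factors $1/b!$ account for the distribution of the branch points. The generator at the neck is null-homologous because the neck separates the base. So we get exactly the composition of the two operators. The signs come from the orientation of $\Hur_b$ and the usual gluing of determinant lines. This proves $d^2=0$ and (2).

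\textbf{Levels.} The energy inequality and \eqref{E:chi} show that a solution, with its weight, raises $\ell_\varphi$ by at most
$$k\kappa+(a+1)\chi^-(F)+(\text{contribution of }\nu)-\eta b .$$
Over the cylinder $\chi^-(F)=b$. In general $\chi^-(F)$ exceeds $b$ by at most $k$ times the number of ends and marked points. Since $\eta>2(a+2)$, we get the estimates in (1) and (3), and the sums over $b$ converge.

\textbf{Splitting.} Degenerate the circle to a node. By transversality, the rigid solutions over the nodal base have no branch point at the node. They are pairs of solutions over $S'$ and $S''$ with the same ramification profile $\mu$ there, together with a matching of the $l(\mu)$ points at which they meet. A node of ramification $\mu_i$ has $\mu_i$ smoothings over a given smoothing of the base. The gluing theorem \cite{RT,PSS} therefore expresses $Z_S$ through the diagonals of the $M^{l(\mu)}$, with multiplicity $|\Aut\mu|\prod\mu_i$. The K\"unneth decomposition of these diagonals gives (4).
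\end{proof}

Let $\langle\cdot,\cdot,\cdot\rangle$ be the invariant of the sphere with three marked points, and define a product on $A$ by $(a_1*a_2,a_3)=\langle a_1,a_2,a_3\rangle$. By (2) and (4) it is supercommutative and associative. The class $1\in H^0(M^k)$ is a unit: the terms with $b=0$ give the pairing, and for $b\geq1$ the unconstrained marked point moves freely, so nothing is rigid. The algebra $A$ does not depend on $\omega_\Sigma$, and orientation preserving diffeomorphisms of $\Sigma$ act on it by automorphisms.

\subsection{A field summand}

\begin{prop}\label{P:field}
There is a non-zero idempotent $e\in A$ with $e*A=\Lambda e$ which is invariant under all orientation preserving diffeomorphisms of $\Sigma$.
\end{prop}

\begin{proof}
Give $\Sigma$ a generic complex structure, with canonical bundle $K_\Sigma$, and put $V=H^0(K_\Sigma)$. Near $K_\Sigma$ the variety $\Pic^k\Sigma$ has a coordinate $\xi\in V^*$ in which the space of sections of the bundle $\xi$ is $\ker\xi$. This follows from $h^1(K_\Sigma)=1$ and Serre duality, see \cite{ACGH}. So near the canonical system $\mathbf P(V)$ we have
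$$\Sym^k\Sigma=\{(s,\xi)\in\mathbf P(V)\times V^*:\ \xi\in s^\perp\}.$$
Let $\epsilon$ be the class dual to $\mathbf P(V)$, and also its pull-back to $\Sigma^k$. The Euler class of $s^\perp$ is $(-1)^{g-1}$ times the point class, so $\epsilon^2\neq0$. The class $\epsilon$ is invariant under diffeomorphisms, since the space of complex structures is connected. Put $W=(QH(N)^{\otimes k})^{S_k}\subset A$.

\textbf{Step 1: an ideal.} Let $Z_\mu\subset\Sigma^{l(\mu)}$ consist of the tuples for which $\sum\mu_iz_i$ is a canonical divisor. Let $I\subset A$ consist of the classes dual to homology classes carried by the sets $Z_\mu\times N^{l(\mu)}$.

Let the data tend to a product almost complex structure and $\nu=0$. Solutions over the three-pointed sphere then converge, after projection, to a holomorphic map to $\Sigma$ from a cover of a tree of spheres. The images of the fibres of this cover are linearly equivalent divisors. Hence $\langle a_1,a_2,a_3\rangle=0$ whenever $a_1\in I$ and $a_3$ is dual to a cycle disjoint from the sets $Z_\mu\times N^{l(\mu)}$. By duality, $I$ is an ideal. Thus
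$$\bar I:=I/(I\cap I^\perp)$$
is an $A$-module and an algebra, possibly without unit.

Abelian differentials with $l$ distinct zeros form strata of complex dimension $2g+l-1$, see \cite{KZ}. For a generic curve this gives $\dim_{\mathbf C}Z_\mu\leq l(\mu)-g+1$. If $l(\mu)<k$, this is less than $l(\mu)/2$, so the pairing vanishes on the corresponding part of $I$. If $l(\mu)=k$, then $Z_\mu$ has exactly half the dimension. It is irreducible, by the uniform position theorem \cite{ACGH} if $g>2$, and because $Z_\mu\cong\Sigma$ if $g=2$. Only its fundamental class contributes to the pairing. Therefore $\bar I=\epsilon\otimes W$.

\textbf{Step 2: a simple spectrum.} The $b=0$ part of the action of $W$ on $\bar I$ is the regular representation of $W$ with its ordinary quantum product. This algebra is a product of fields. So a generic $w\in W$ with complex coefficients acts with simple spectrum at this order. The discriminant of the full action of $w$ is a series in $T^\eta$ whose coefficients involve only periods of $\omega_N$, and its first coefficient is non-zero. By the choice of $\eta$ the series is non-zero. Hence $\bar I$ is a direct sum of one-dimensional ideals, with distinct eigenvalues of $w$.

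\textbf{Step 3: the product on $\bar I$ is not zero.} Let $\alpha\in H^*(N)$ be homogeneous, and let $\hat\alpha\in W$ be the sum of its $k$ pull-backs to $N^k$. Consider the part of
\begin{equation}\label{E:triple}
\langle\epsilon\otimes1,\ \epsilon\otimes1,\ \epsilon\otimes\hat\alpha\rangle
\end{equation}
which has $b=6g-6$ and degree one over $\Sigma$.

In a limit as in Step 1, one component of the cover maps isomorphically to $\Sigma$ and the others map to points. If this component has degree $k'$ over the base, then the three divisors are the sums of a fixed divisor of degree $k-k'$ with three fibres of a map $\Sigma\to\mathbf P^1$. Counting branch points shows that for generic $\Sigma$ such maps depend on at most $2k'-g+1$ parameters. So the triples of divisors form a set of dimension at most $k+k'-g+1\leq3g-3$.

In the part of dimension $3g-3$ we have $k'=k$, the map is simply branched, and the three fibres are distinct and reduced. All $6g-6$ branch points are then used, so the cover is $\Sigma$ itself. These configurations are regular in the $\Sigma$ direction, since a generic $\Sigma$ is a regular value of the map from the Hurwitz space to the moduli space of curves. Three generic cycles dual to $\epsilon$ have total codimension $3g-3$. They meet only this part, in finitely many points.

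We compute their signed number on the variety of pencils of degree $k$ with three chosen members; compare \cite{BT}. Near the canonical system this variety consists of planes $P\subset V$, points $s_1,s_2,s_3\in\mathbf P(P)$ and covectors $\xi\in P^\perp$. The class $\epsilon$ is the Thom class of $s^\perp$. So the number is
$$\int_{\{(P,s_1,s_2,s_3)\}}{\rm Eu}(s_1^\perp/P^\perp)\,{\rm Eu}(s_2^\perp)\,{\rm Eu}(s_3^\perp)=-1 .$$
Indeed, the last two factors fix $s_2$, $s_3$ and hence $P$, and $s_1^\perp/P^\perp=(P/s_1)^*$ has degree $-1$ on $\mathbf P(P)$.

Over each of these configurations it remains to count maps to $N$ from a fixed curve of genus $g$, with the constraint $\alpha$. By the composition law \cite{RT} the count is $\int_N\alpha*\mathfrak e^{\,g}$, where $\mathfrak e$ is the quantum Euler class of $N$. This class is invertible since $QH(N)$ is semisimple. So the count is non-zero for some $\alpha$.

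No other part of \eqref{E:triple} cancels it. An exponent of $T$ determines $b$ and $\omega_N(u)$, and the index formula then determines the degree over $\Sigma$.

\textbf{Step 4.} By Steps 2 and 3, the algebra $\bar I$ contains a non-zero idempotent. So $I$ is not nilpotent, and it contains a local factor $e*A$ of $A$. The pairing is non-degenerate on this factor, so it embeds in $\bar I$. As $w$ has only one eigenvalue on a local factor, $e*A=\Lambda e$.

Finally, $e*t\neq0$ for some $t\in\epsilon\otimes W$. The image $e'$ of $e$ under a diffeomorphism also spans a field summand and satisfies $e'*t\neq0$, so $e'\in I$. It has the same eigenvalue of $w$ as $e$. By Step 2, $e'=e$.
\end{proof}

\subsection{Proof of Theorem \ref{T:qm}}

From now on $C$ denotes constants which may depend on the symplectic form and on $\varphi$, but not on Hamiltonians or on their auxiliary data. We write $H\#H'$ for a Hamiltonian generating the composition, and put $\bar H_t=-H_{-t}$.

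Let $e_H$ be the homology class in $C(H)$ defined by a plane with one output and one marked point labelled by $e$. Let $c_\varphi(H)$ be its level with respect to $\ell_\varphi$. We have $(e,e)\neq0$ and
$$\sum_i a_i\otimes(e*a^i)=(e,e)^{-1}\,e\otimes e .$$
So Proposition \ref{P:TQFT} has the following consequences on homology.
\begin{itemize}
\item The class $e_H$ is non-zero, because closing the plane by another one, with two labels $e$, gives $\langle e,e,e\rangle=(e,e)$.
\item A cylinder from $H$ to $H'$ sends $e_H$ to $e_{H'}$. A pair of pants sends $e_H\otimes e_{H'}$ to $e_{H\#H'}$.
\item A cylinder from $H$ to $H$ with a label $e$ is a projection onto $\Lambda e_H$.
\item A cylinder with two outputs $H,\bar H$ and a label $e$ gives the class $(e,e)^{-1}e_H\otimes e_{\bar H}$.
\end{itemize}
The last base can be taken flat, and the pair of pants can be given arbitrarily small curvature \cite{EP,McS}. Levels of homology classes add under tensor product. Hence
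\begin{gather}
c_\varphi(H')\leq c_\varphi(H)+k\int_0^1\max(H_t'-H_t)\,dt+C,\label{E:Lip}\\
c_\varphi(H\#H')\leq c_\varphi(H)+c_\varphi(H')+C,\qquad c_\varphi(H)+c_\varphi(\bar H)\leq C.\label{E:sub}
\end{gather}
By \eqref{E:Lip}, up to a bounded error $c_\varphi$ is independent of the data and is defined for degenerate $H$ by perturbation. Two Hamiltonians of zero mean which define the same element of the universal cover $\widetilde{\Ham}(M)$ are joined by a flat cylinder. So $c_\varphi$ is a function on $\widetilde{\Ham}(M)$, again up to a bounded error.

From \eqref{E:sub} we get $c_\varphi(H\#H')\geq c_\varphi(H)-c_\varphi(\bar H')-C\geq c_\varphi(H)+c_\varphi(H')-C$. Thus $c_\varphi$ is a quasi-morphism. Let $\mu_\varphi$ be its homogenization, which we also evaluate on Hamiltonians of non-zero mean. Then $\Psi_\varphi=\mu_\varphi-\mu_0$ satisfies
\begin{equation}\label{E:Psi}
|\Psi_\varphi-(c_\varphi-c_0)|\leq C,
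\end{equation}
and it is $k$-Lipschitz by \eqref{E:Lip}.

Now let $H$ be a small non-degenerate perturbation of an autonomous Hamiltonian. Write $C(H)=C'\oplus C''$, where $C'$ is spanned by the generators all of whose orbits are simple. The differential $d_0$ preserves the class of each orbit. Apply Proposition \ref{P:simple} to the first $k$ multiples of the Hamiltonian, and contract one non-simple tensor factor in each summand of $C''$. We obtain a contraction $Q$ of $(C'',d_0)$ which preserves $\Phi$ and raises the action by at most $\beta_N+1$. Extend it by zero to $C'$.

Since $\eta/2>\beta_N+1$, the operators $Qd'$ and $d'Q$ strictly lower both $\ell_0$ and $\ell_\varphi$. So the geometric series in the homological perturbation lemma converge. They give a differential on $C'$ and mutually inverse homotopy equivalences between $C'$ and $(C(H),d)$ which raise neither $\ell_0$ nor $\ell_\varphi$. But $\ell_0=\ell_\varphi$ on $C'$. Hence $c_\varphi(H)=c_0(H)$. By \eqref{E:Psi} and homogeneity, $\Psi_\varphi$ vanishes on autonomous flows.

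The orbits of a Hamiltonian loop are contractible, since $\pi_1(M)$ has trivial centre. So $c_\varphi=c_0$ for its small perturbations, and $\Psi_\varphi$ vanishes on the central subgroup $\pi_1(\Ham(M))$. Therefore $\Psi_\varphi$ descends to $\Ham(M)$.
\qed

\subsection{Localization of the spectral invariant}

To compute $\Psi_\varphi$ we need to know which generators carry the class $e_H$. Let $E_1$ be the chain map given by the cylinder with $\mathbf K=H\,dt$ and one label $e$, and put $E=E_1^3$. Write $c=c_\varphi(H)$.

\begin{lem}\label{L:rank}
There are a cycle $u$ representing $e_H$, a cocycle $v\colon C(H)\to\Lambda$ with $v(u)=1$, and an operator $Y$ such that
$$E-u\otimes v=dY+Yd,$$
$$\|u\|\leq \exp(c+C),\qquad\|v\|\leq \exp(-c+C),\qquad\|Y\|\leq \exp C .$$
\end{lem}

\begin{proof}
We follow an idea of Kislev and Shelukhin \cite{KS}. Fix a small non-degenerate $H_0$ and its data, independently of $H$. Multiplication by cycles of least level representing $e_{\bar H}$ and $e_H$ gives maps $p\colon C(H)\to C(H_0)$ and $i\colon C(H_0)\to C(H)$. By \eqref{E:sub} they raise the level by at most $-c+C$ and $c+C$.

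Deforming the four-holed sphere shows that $ip$ is homotopic to multiplication by the product of the two cycles. This product represents $e_{H_0}$ and has level at most $C$. Since $C(H_0)$ is a fixed complex, it differs from the cycle $u_0$ defining $e_{H_0}$ by the boundary of a chain of level at most $C$. So $ip$ is homotopic to $E_1$. All bases used here have bounded curvature, so the homotopies have bounded norm.

Thus $E$ is boundedly homotopic to $i(pE_1i)p$. The map $pE_1i$ has bounded norm, and on the homology of $C(H_0)$ it is the projection defined by $e$. It is therefore boundedly homotopic to a fixed map $u_0\otimes v_0$. Take $u=iu_0$ and $v=v_0p$.
\end{proof}

The complex $C(H)$, the class $e_H$ and the map $E$ depend on $\omega_\Sigma$ and $H$ only through the vector field $X_H$. Suppose that this field is also Hamiltonian for a second area form, and that the data $(J,\nu)$ are allowed for both forms. Then the same complex has a second level function. Changing $\varphi$ also gives a second level function. Let $\ell$ and $\ell'$ be two level functions obtained in these ways, and let $c$ and $c'$ be the levels of $e_H$.

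\begin{lem}\label{L:block}
Suppose that the generators are divided into blocks, and that the matrix entries of $d$ and $E$ between different blocks lower $\ell$ by at least $R$. Suppose that $|\ell'-\ell|\leq R/10$ on generators, and that $R$ is large in terms of the constants $C$ for $\ell$ and $\ell'$. Then there is a block $B$, independent of $\ell'$, such that
$$\min_B(\ell'-\ell)-C\leq c'-c\leq\max_B(\ell'-\ell)+C .$$
\end{lem}

\begin{proof}
Let $P_B$ be the projection to a block, and take $u,v,Y$ from Lemma \ref{L:rank} for $\ell$. The numbers $\theta_B=v(P_Bu)$ add up to $1$. For $B\neq B'$ we have
$$\theta_B\theta_{B'}=vP_B(E-dY-Yd)P_{B'}u .$$
Since $vd=0$ and $du=0$, each term contains an entry of $d$ or $E$ between different blocks. So $|\theta_B\theta_{B'}|\leq \exp(C-R)$. It follows that $|\theta_B|=1$ for exactly one block $B$.

Take $u',v',Y'$ for $\ell'$. Computing $Eu'$ and $v'E$ in two ways gives
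$$u'-u=d(Y-Y')u',\qquad v'-v=v'(Y-Y')d .$$
We have $|c'-c|\leq R/10$. Hence $v(P_Bu')$ and $v'(P_Bu)$ differ from $\theta_B$ by at most $\exp(C-6R/10)$, and both have absolute value $1$. Therefore
$$1\leq\|v'\|'\,\|P_Bu\|'\leq\exp\big(-c'+c+\max_B(\ell'-\ell)+C\big).$$
The other inequality follows in the same way from $v(P_Bu')$.
\end{proof}

\subsection{Flows with $k$ saddles}

Functions on $\Sigma$ are regarded as functions on $M$. For an area form $\varpi$ on $\Sigma$ of total area at most $a$, put $\zeta_\varpi(G)=\mu_0(G)$. By the proof of Theorem \ref{T:qm}, this functional is monotone, is linear on Poisson commuting functions, and satisfies $\zeta_\varpi(1)=k$. By Section \ref{S:conv} and Proposition \ref{P:field}, we have $\zeta_{\psi^*\varpi}(G\circ\psi)=\zeta_\varpi(G)$ for \emph{every} orientation preserving diffeomorphism $\psi$.

We use the following model of $\Sigma$. Take the torus $\R/3\Z\times\R/(g-1)\Z$ with coordinates $x,y$, oriented by $dy\wedge dx$. At each height $y=i-\frac12$ cut it along the slits $0\leq x\leq\frac12$ and $1\leq x\leq\frac32$, and glue the two slits crosswise. The result has genus $g$. Reduction of $x$ modulo $1$ is a three-sheeted cover
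$$\pi\colon\Sigma\to\R/\Z\times\R/(g-1)\Z$$
with $k$ simple ramification points. The part $i-1\leq y\leq i$ is $\Sigma^i$. Let $\fA$ be the annulus $|y|\leq\frac14$. We call $\{|y|<\frac18\}$ the \emph{layer}, and the rest of $\fA$ the \emph{collar}. We consider area forms equal to $\kappa\,dy\wedge dx$ on $\fA$, where $\kappa>0$ is constant.

A function $G$ on $\Sigma$ is \emph{admissible} if:
\begin{itemize}
\item on $\fA$ it is a function of $y$ with $G'\leq1$, and $G'=1$ on the collar;
\item outside the layer it has exactly $k$ critical points, which are non-degenerate saddles with distinct values;
\item there is a closed form $\beta$, cohomologous to $dx$, such that $\beta(X_G)>0$ at all other points outside the layer.
\end{itemize}
For example, take $y\in(0,g-1)$, smooth out its jump inside the layer, and add small functions which are constant near the saddles so as to separate the critical values. Call this function $G^0$.

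We say that $\fA$ is \emph{thin} if
$$|\zeta_\varpi(q)|\leq\frac{\max|q|}{2(1+\max_\fA|G'|)}$$
for all functions $q$ supported in $\fA$. This holds once $\fA$ has a small enough fraction of the total area. Indeed, if $\fA$ has $L$ disjoint images under area preserving diffeomorphisms, then $L|\zeta_\varpi(q)|\leq k\max|q|$. By Moser's theorem, thinness is only a choice of coordinates.

Let $G_1,\ldots,G_m$ be admissible functions which agree on $\fA$, with forms $\beta_1,\ldots,\beta_m$. Let $H_K$ be a Hamiltonian whose flow consists of $m$ \emph{steps}, the $j$-th being the time-$K$ flow of $G_j$. We take $mK/\kappa$ irrational, so that there are no periodic orbits in the collar. A \emph{configuration} is a generator for $H_K$ on $\Sigma$, possibly degenerate, and its $k$ trajectories are called \emph{particles}. In this subsection $O(\cdot)$ and $o(\cdot)$ refer to $K\to\infty$ and are uniform over configurations.

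Each $\beta_j-dx$ is exact. So for a particle outside the layer
\begin{equation}\label{E:Lyap}
\int dx=\sum_j\int_{\text{step }j}\beta_j+O(1),
\end{equation}
and every term of the sum is non-negative.

Suppose that a configuration $\bx$ avoids the layer. It is null-homologous, so all these terms are $O(1)$. The level circles of $G_j$ have bounded length and positive integer periods of $\beta_j$. Hence the particles have length $O(1)$. Also, each of them spends flow time $O(1)$ outside any given neighbourhood of the saddles. Since the critical values are distinct, in step $j$ each particle comes $o(1)$-close to exactly one saddle $z$ of $G_j$. Let $n_{jz}$ be the number of particles which choose $z$, and put
$$\mathcal V(\bx)=\sum_{j,z}n_{jz}G_j(z).$$
This number lies in a finite set independent of $K$, and
\begin{equation}\label{E:action}
\cA(\bx)=K\mathcal V(\bx)+o(K).
\end{equation}

\begin{lem}\label{L:gap}
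Suppose that $\fA$ is thin, and put $\mathcal Z(\lambda)=\lambda\sum_j\zeta_{\lambda\varpi}(G_j)$.
\begin{enumerate}
\item The function $\mathcal Z$ is continuous at $1$. For all small $\delta>0$ the number $\mathcal V_\delta=(\mathcal Z(1)-\mathcal Z(1-\delta))/\delta$ has the form $\sum n_{jz}G_j(z)$, with integers $n_{jz}\geq0$ and $\sum_zn_{jz}=k$.
\item Given such a $\delta$ and $\varphi\in\cQ$, for all large $K$ the difference $c_\varphi(H_K)-c_0(H_K)$ lies within $C$ of the convex hull of the numbers $\Phi(\bx)$, where $\bx$ avoids the layer and $\mathcal V(\bx)=\mathcal V_\delta$. The constant $C$ does not depend on $m$ or on the $G_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $0\leq h\leq 1$ be a function of $y$ which is supported in the interior of $\fA$ and equals $1$ on the layer. For $(\lambda,t)$ in a small square centred at $(1,0)$, the function $\lambda G_j+th$ has the Hamiltonian vector field $X_{G_j}$ with respect to the area form $(\lambda+th')\varpi$. For these data the action of a configuration is $\lambda\cA+t\cB$, where
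$$\cB(\bx)=\sum_{\text{particles in the layer}}\Big(mK-\kappa\int dx\Big).$$
If $\bx$ avoids the layer, then $\cB(\bx)=0$. Otherwise \eqref{E:Lyap} and the vanishing of the total homology class give
\begin{equation}\label{E:B}
\cB(\bx)\geq mK-O(1).
\end{equation}
All orbits have length $O(K)$, so $\cA$ and $\cB$ are $O(K)$. Moreover $\Phi=O(1)$, because each step of a particle is a power of a simple closed curve followed by an arc of bounded length.

Make $H_K$ non-degenerate by adding a Hamiltonian on $\Sigma$ supported off the collar and a Morse function on $N$. We take both so small that each generator is close to a configuration, has the same $\Phi$, and obeys the same estimates. Choose $J$ close to a product and $\nu$ small, so that the data are allowed for the whole square. We obtain one complex with levels $\ell^{\lambda,t}$, taken with $\varphi=0$, which are affine in $(\lambda,t)$. Let $c^{\lambda,t}$ be the level of $e_{H_K}$.

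Let one block consist of the generators which meet the layer, and divide the others into blocks according to $\mathcal V$. By \eqref{E:action} and \eqref{E:B}, generators from different blocks differ in $\cA$ or in $\cB$ by at least a positive constant times $K$. The drop of $\ell^{\lambda,t}$ along a matrix entry of $d$ or $E$ is an affine function which is at least $-C$ on the whole square. Its gradient is the difference of the vectors $(\cA,\cB)$. So the entries between different blocks lower $\ell^{1,0}$ by at least $R=\rho K$, where $\rho>0$ is independent of $K$.

For small $\delta$ and large $K$, Lemma \ref{L:block} applies to $\ell=\ell^{1,0}$ and to each of $\ell^{1,\delta}$, $\ell^{1-\delta,0}$ and $\ell+\Phi$, with the same block $B$. Since $c_0$ is a quasi-morphism,
\begin{equation}\label{E:lin}
c^{\lambda,t}=K\sum_j\zeta_{(\lambda+th')\varpi}(\lambda G_j+th)+O(1).
\end{equation}

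We have $(1+\delta h')\varpi=\psi^*\varpi$ for $\psi(x,y)=(x,y+\delta h(y))$. The function $(G_j+\delta h)\circ\psi^{-1}-G_j$ is a function of $y$ supported in $\fA$, of size at most $\delta(1+\max_\fA|G_j'|)$. By thinness and \eqref{E:lin}, $c^{1,\delta}-c^{1,0}\leq\delta mK/2+O(1)$. In view of \eqref{E:B}, the block $B$ avoids the layer.

Let $\mathcal V$ be its value. By \eqref{E:action}, $c^{1,0}-c^{1-\delta,0}=\delta K\mathcal V+o(K)$. There are finitely many possible values, so \eqref{E:lin} gives $\mathcal V=\mathcal V_\delta$ for large $K$. Continuity of $\mathcal Z$ follows from \eqref{E:lin} and $\cA=O(K)$. This proves (1). The level $\ell+\Phi$ gives (2).
\end{proof}

The following formula has the same form as the one found by Py for his Calabi quasi-morphism \cite{Py}.

\begin{lem}\label{L:zeta}
For admissible $G$ we have $\zeta_\varpi(G)=\sum_zG(z)$, where $z$ runs over the $k$ saddles.
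\end{lem}

\begin{proof}
First suppose that $\fA$ is thin. Apply Lemma \ref{L:gap}(1) with $m=1$ to each of the forms $\lambda\varpi$, $0<\lambda\leq1$. The function $\lambda\zeta_{\lambda\varpi}(G)$ is continuous and tends to $0$ as $\lambda\to0$. Its lower left derivative is everywhere at least $k\min_zG(z)$. Hence
\begin{equation}\label{E:lower}
\zeta_\varpi(G)\geq k\min_zG(z).
\end{equation}

We claim that $\zeta$ vanishes on functions supported in a non-separating annulus. Let $\chi(y)$ increase from $0$ to $1$ inside the layer, equal $1$ on $[\frac18,\frac5{16}]$, and decrease to $0$ on $[\frac5{16},\frac38]$. For every $L>0$ the function $G^0-L\chi$ is admissible, and its saddle values are positive. Also $G^0\leq g$. If $\fA$ is thin for $G^0-L\chi$, then \eqref{E:lower} gives $\zeta(\chi)\leq kg/L$. Any compact non-separating annulus can be placed inside $\{\frac14<y<\frac5{16}\}$ by a choice of coordinates in which $\fA$ is as thin as we like. The claim follows by invariance and monotonicity, on letting $L\to\infty$.

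Now let $G$ be admissible. The level component through a saddle $z$ has a neighbourhood which is a pair of pants bounded by level circles. Let $0\leq\chi_z\leq1$ be a function of $G$ on it, extended by zero, and equal to $1$ near the critical component. All level circles have non-zero period of $dx$, so they are non-separating. By the claim, $\zeta(\chi_z)$ does not depend on the choice of $\chi_z$, and
$$\sum_z\zeta(\chi_z)=k,\qquad \zeta(G)=\sum_z\zeta(\chi_zG)=\sum_zG(z)\zeta(\chi_z).$$
The last equality is obtained by shrinking the supports.

A pair of pants with non-separating boundary circles has connected complement. So if the support of $\chi_z$ is small, then an area preserving diffeomorphism carries it into $\{\chi_{z'}=1\}$. Thus $\zeta(\chi_z)\leq\zeta(\chi_{z'})$ for all $z,z'$, and all these numbers equal $1$.
\end{proof}

\subsection{Braids traced by saddles}

Fix $i$, and let $z_1,z_2\in\Sigma^i$ be the ramification points over $x=0$ and $x=\frac12$. Consider embedded arcs joining $\pi(z_2)$ to $\pi(z_1)$ in $\pi(\Sigma^i\setminus\fA)$. Call such an arc \emph{good} if exactly one of its lifts joins $z_2$ to $z_1$.

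For a good arc the two monodromy transpositions are distinct. So the preimage of a small disc $D$ around it is a disc $\widetilde D$, and the cube of the half twist in $D$ lifts to a diffeomorphism supported in $\widetilde D$. We take this cube to be a translation near the two branch points, so that the lift is smooth. Join the cube and its lift to the identity by isotopies $\tau_s$ and $\tilde\tau_s$ supported in $D$ and $\widetilde D$. Then
$$\pi_s=\tau_s\circ\pi\circ\tilde\tau_s^{-1}$$
is a \emph{loop} of branched covers. Along it $z_1$ and $z_2$ trade places inside $\widetilde D$, that is, along the lifted arc up to homotopy.

The horizontal arc $\frac12\leq x\leq1$ is good. Let $B_0$ be its lift from $z_2$ to $z_1$. The boundary of a disc around the arc $0\leq x\leq\frac12$ has trivial monodromy, so the Dehn twist about it lifts to $\Sigma$. The powers of this twist therefore give more good arcs, with lifts $B_r$. The component of the preimage of the disc which contains $z_1,z_2$ is an annulus. Its core is non-separating and has zero period of $dx$. The arc $B_0$ crosses the boundary of the annulus once near each end. So in $\pi_1(\Sigma,z_2)$
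$$u_r:=B_rB_0^{-1}=c_1^{\,r}c_2^{\,r},$$
where $c_1$ represents the core, and $c_2$ is the conjugate of $c_1^{\pm1}$ by a loop on which $dx$ has period $1$. The periods show that this loop does not commute with $c_1$. Hence $c_1,c_2$ do not commute, and they generate a free group. So $u_1,u_2$ generate a free group $\Gamma^i$ of rank two. Let $\iota$ be its automorphism which inverts $u_1$ and $u_2$.

Exchange the two points along $B_r$ and then along $B_0$. The point $z_2$ traces $u_r$, and $z_1$ traces a loop which $B_0$ conjugates to $u_r^{-1}$. By concatenation, for every $w\in\Gamma^i$ we obtain a loop $\pi_s$ of branched covers along which two ramification points trace $w$ and $\iota w$. The loop is constant outside a compact subset of $\Sigma^i\setminus\fA$.

\begin{prop}\label{P:value}
For each $\varphi\in\cQ$ there is a constant $C_\varphi$ with the following property. Given $w\in\Gamma^i$ and a finite subset of $\cQ$, there is $f\in\Ham(\Sigma)$ supported in the interior of $\Sigma^i$ such that
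$$|\Psi_\varphi(f\times\Id)-\varphi(w)-\varphi(\iota w)|\leq C_\varphi$$
for all $\varphi$ in this subset.
\end{prop}

\begin{proof}
Choose coordinates in which $\fA$ is thin for $G^0$. Let $G^{(s)}$ equal $y\circ\pi_s$ outside $\fA$ and $G^0$ on $\fA$, and put $\beta^{(s)}=\pi_s^*dx$. Outside the layer, the critical points of $G^{(s)}$ are the ramification points of $\pi_s$. They are non-degenerate saddles, and away from them $\beta^{(s)}$ is positive on the flow.

By compactness there are $r,\rho>0$ such that, for all $s$, the $2r$-discs around the saddles are embedded and disjoint, and a trajectory which crosses one of the annuli with radii $r/2$ and $r$ has $\int\beta^{(s)}>\rho$. Choose $m$ so large that, when $s$ changes by at most $1/m$:
\begin{itemize}
\item each saddle traces an arc of length less than $r/2$, over which all the forms $\beta^{(s)}$ have integral less than $\rho/10$ in absolute value;
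\item $\beta^{(s)}$ changes by the differential of a function of size less than $\rho/10$.
\end{itemize}
Put $\beta_j=\beta^{(j/m)}$. Let $G_j$ be a perturbation of $G^{(j/m)}$ by a function which is constant near each saddle, so small that the properties above persist. We arrange that the $G_j$ agree outside a compact subset of $\Sigma^i\setminus\fA$. We also arrange that the $2m$ saddle values in $\Sigma^i$ and the $k-2$ remaining saddle values are linearly independent over $\Q$. Then the $G_j$ are admissible.

By Lemma \ref{L:zeta}, the number $\mathcal V_\delta$ in Lemma \ref{L:gap} equals $\sum_{j,z}G_j(z)$. Let $\bx$ be a configuration which avoids the layer and has $\mathcal V(\bx)=\mathcal V_\delta$. A particle outside $\Sigma^i$ chooses the same saddle in every step. So linear independence gives $n_{jz}=1$ for all $j$ and $z$.

We show that the particles follow the saddles. Consider a particle between its closest approach to a saddle $z$ in step $j$ and its closest approach to a saddle $z'$ in step $j+1$, with indices modulo $m$. Join its ends to $z$ and $z'$ by short segments, and append the reversed arc traced by $z'$. We get a path $P$ between saddles of $G_j$.

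If the two pieces of trajectory stay in the $r$-discs around $z$ and $z'$, then $P$ is a contractible loop. Otherwise one of them crosses an annulus as above, and
$$\int_P\beta_j\geq\rho-\tfrac{3}{10}\rho-o(1)>0 .$$
Since all $n_{jz}=1$, the $k$ paths $P$ for a given $j$ form a cycle $P_j$. The configuration is homologous to $\sum_jP_j+w+\iota w$, and $w+\iota w$ is null-homologous. Therefore
$$\sum_j\int_{P_j}\beta_j=\int_\bx dx=0,$$
and every $P$ is a contractible loop. Thus $\bx$ consists of an orbit in the class $w$, an orbit in the class $\iota w$, and contractible orbits. Hence $\Phi(\bx)=\varphi(w)+\varphi(\iota w)$.

By Lemma \ref{L:gap}(2) and \eqref{E:Psi}, for large $K$ the time-one map of $H_K$ satisfies the required inequality. Let $f$ be its composition with the time $-mK$ map of $G_1$. Then $f$ is supported in the interior of $\Sigma^i$. By Theorem \ref{T:qm}, the value of $\Psi_\varphi$ has changed by at most its defect.
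\end{proof}

\subsection{Proof of Theorem \ref{T:indep}}

We obtain elements of $\cQ$ by a version of the construction of Barge and Ghys \cite{BG}. Let $q$ be a smooth function on the unit tangent bundle of $\Sigma$ with $q(-v)=-q(v)$. Away from its centre, the sides of a hyperbolic triangle are exponentially close in pairs. So the integral of $q$ over the boundary of a triangle is uniformly bounded. It follows that integration of $q$ over closed geodesics is a homogeneous quasi-morphism on $\pi_1(\Sigma)$.

The vectors tangent to complete geodesics without transverse self-intersections form a closed set, which misses every non-simple closed geodesic. Choose $q$ supported near a pair of opposite tangent vectors of such a geodesic, and rescale. We get an element of $\cQ$ which is non-zero on this geodesic and vanishes on any prescribed finite set of geometrically distinct closed geodesics.

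The group $\Gamma^i$ is non-elementary, so it contains an element $s$ whose geodesic has a transverse self-intersection. Choose $t\in\Gamma^i$ which does not commute with $s$, and put
$$w(l)=s^{l}\,t^{l^2}s^{l^3}t^{l^4}.$$
For large $l$ the geodesic of $w(l)$ consists, up to arcs of bounded length, of four long stretches which spiral along the geodesics of $s$ and $t$. Consecutive stretches follow different axes, and their lengths are of orders $l,l^2,l^3,l^4$, in this cyclic order. The same holds for $\iota w(l)$, with $\iota s$ and $\iota t$. Hence both elements are primitive, and $w(l)$ is non-simple. Also $w(l)$ is not conjugate to $\iota w(l)^{-1}$, for which the cyclic order is the opposite one.

Choose such elements $w_j\in\Gamma^{i_j}$ with rapidly increasing $l$, so that the geodesics belonging to different $j$ have different lengths. Then there are $\varphi_1,\ldots,\varphi_m\in\cQ$ for which the matrix with entries $\varphi_i(w_j)+\varphi_i(\iota w_j)$ is diagonal and invertible.

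Apply Proposition \ref{P:value} to the powers $w_j^L$. We obtain $f_j$ for which the matrix with entries $\Psi_{\varphi_i}(f_j\times\Id)$ is $L$ times this diagonal matrix, up to an error bounded independently of $L$. For large $L$ it is invertible, and its inverse gives the combinations $\Psi_i$.
\qed

\subsection{Proof of Theorem \ref{T:main}}

Take $f_j$ and $\Psi_i$ from Theorem \ref{T:indep}, and write $f_j$ for $f_j\times\Id$. Let $D>0$ bound the defects of the $\Psi_i$. They vanish on autonomous maps, so
\begin{equation}\label{E:norm}
|\Psi_i(f)|\leq D\,\|f\|_{\Aut}\qquad\text{for all }f\in\Ham(M).
\end{equation}
Fix an integer $L\geq4mD$, and for $n\in\Z^m$ put $F(n)=f_1^{Ln_1}\cdots f_m^{Ln_m}$. The value of $\Psi_i$ on $F(n)F(n')^{-1}$ differs from $L(n_i-n_i')$ by at most $2mD$. Together with \eqref{E:norm} and bi-invariance, this gives
$$\frac{L}{2D}\max_i|n_i-n'_i|\leq\|F(n)F(n')^{-1}\|_{\Aut}\leq L\sum_i|n_i-n_i'|\,\|f_i\|_{\Aut}.$$
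This proves (2). If $m=g-1$ and $i_j=j$, then the $f_j$ have disjoint supports and $F$ is a homomorphism. This proves (1).
\qed

\section{Comparison of the autonomous and Hofer metrics}

We prove Theorem \ref{T:Hofer}. By Theorem \ref{T:indep} there are $\varphi\in\cQ$ and $f\in\Ham(M)$ with $\Psi_\varphi(f)>0$. Let $D$ be the defect of $\Psi_\varphi$. For $h\in\Aut^m$ we have $|\Psi_\varphi(h)|\leq mD$. Since $\Psi_\varphi$ is $k$-Lipschitz,
$$k\,d_{\rm Hofer}(f^r,h)\geq r\,\Psi_\varphi(f)-mD,$$
as required.

The quasi-morphisms $\Psi_i$ are also bounded on the Hofer unit ball. So Theorem \ref{T:main} remains true, with the same proof, for the word metric whose generators are all autonomous maps together with all maps of Hofer norm at most one.

\end{document}
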